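\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\K}{\mathcal{K}}
\newcommand{\Ksat}[1]{\K^{#1\text{-sat}}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\rest}{\upharpoonright}
\DeclareMathOperator{\tp}{ga-tp}
\DeclareMathOperator{\gS}{ga-S}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\LS}{LS}
\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bc}{\bar{c}}
\newcommand{\bi}{\bar{\imath}}
\newcommand{\bj}{\bar{\jmath}}

\title[Tameness and categoricity transfer in ZFC]{Tameness and categoricity transfer in ZFC for abstract elementary classes with amalgamation}
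\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive locality of types and categoricity transfers from categoricity in one cardinal, in abstract elementary classes with amalgamation. No cardinal arithmetic, large cardinal or tameness hypothesis is used. Write $H_1 := \beth_{(2^{\LS(\K)})^+}$.

\begin{theorem}\label{abstract-thm}
Let $\K$ be an abstract elementary class with amalgamation and no maximal models, categorical in some $\lambda > \LS(\K)$.
\begin{enumerate}
\item Galois types over saturated models of size less than $\lambda$ are determined by their restrictions to models of size $\LS(\K)$.
\item If $\lambda \ge H_1$, then $\K$ is categorical in $H_1$.
\item If $\lambda > \LS(\K)^{+\omega}$ is a successor, then $\K$ is categorical in every $\lambda' \ge \min(\lambda, H_1)$, and is $\chi$-tame for some $\chi < H_1$.
\end{enumerate}
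\end{theorem}

The third part is Shelah's categoricity conjecture from a successor, for classes with amalgamation and with the conjectured threshold. The main tool is a reflection argument that takes the place of the weak diamond.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Shelah's categoricity conjecture \cite[N.4.3]{shbook} predicts that an abstract elementary class (AEC) $\K$ which is categorical in one cardinal above $H_1 := \beth_{(2^{\LS(\K)})^+}$ is categorical in all of them. For classes with amalgamation, Shelah \cite{sh394} proved that categoricity in a successor $\lambda > H_2 := \beth_{(2^{H_1})^+}$ descends to the interval $[H_2, \lambda]$. He left three problems open: going up, lowering $H_2$ to $H_1$, and allowing $\lambda$ to be a limit. Grossberg and VanDieren \cite{gv1, gv2} went up under the additional hypothesis of tameness, and conjectured that tameness follows from categoricity.

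VanDieren and Vasey \cite{vv} attacked the third problem. From categoricity in a sufficiently large $\lambda$ of any cofinality, they obtained partial saturation, weak tameness with some constant below $H_1$, good frames above $H_1$, and categoricity in $H_2$. Vasey \cite{va-sat} then showed that the model of size $\lambda$ is always saturated.

Two later developments describe the present state of the subject. Assuming the weak generalized continuum hypothesis (WGCH), Vasey \cite{va-spec}, building on joint work with Shelah \cite{shva}, solved all three problems. In ZFC, a recent preprint of OpenAI \cite{oai-ev} proves the \emph{eventual} form of the conjecture for all AECs, with a threshold that is not specified. A companion preprint \cite{oai-ch} shows under CH that $H_1$ is not a threshold for arbitrary AECs. What remains is to determine what ZFC proves at the conjectured threshold when amalgamation is assumed.

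Our first result holds for every categoricity cardinal (it is Theorem \ref{tame-thm}):

\begin{theorem}\label{intro-tame}
Let $\K$ be an AEC with amalgamation and no maximal models, categorical in $\lambda > \LS(\K)$. Then $\K$ is $(\LS(\K), \chi)$-weakly tame for every $\chi \in (\LS(\K), \lambda)$.
\end{theorem}

The earlier ZFC results \cite{sh394, vv, va-sat} need $\lambda$ to be large and give only an unspecified constant below $H_1$. The constant $\LS(\K)$ had been reached with the weak diamond \cite{va-two, va-spec}. Theorem \ref{intro-tame} yields a good frame in every cardinal strictly between $\LS(\K)$ and $\lambda$ (Corollary \ref{frame-cor}). It also shows that categoricity in \emph{any} $\lambda \ge H_1$ implies categoricity in $H_1$ (Corollary \ref{h1-cor}).

Our main result solves the first two of Shelah's problems in ZFC (see Section \ref{transfer-sec} for the proof):

\begin{theorem}\label{main-thm}
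Let $\K$ be an AEC with amalgamation and arbitrarily large models. Assume that $\K$ is categorical in some $\lambda \ge \LS(\K)^{+\omega}$, and in some successor cardinal greater than $\LS(\K)^+$ (which may be $\lambda$ itself). Then there is $\chi < H_1$ such that $\K$ is $\chi$-tame and categorical in every $\lambda' \ge \min(\lambda, \chi)$.
\end{theorem}

The bounds are the right ones. The Hart--Shelah examples \cite{hs, bk} have amalgamation and arbitrarily large models, and are categorical exactly in $\aleph_0, \ldots, \aleph_n$. For the necessity of $H_1$, see the examples in \cite{va-spec}.

\begin{remark}\label{open-rmk}
We do not prove the full conjecture for classes with amalgamation. The case left open is that of a class categorical in a limit $\lambda \ge H_1$ but in no successor above $\LS(\K)^+$. The successor is used only in Lemma \ref{no-vp}, to exclude Vaughtian pairs.
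\end{remark}

The weak diamond is normally used to show that an independent amalgam is unique, by building many models and comparing them. We instead build a single long chain in which a given configuration recurs at stationarily many places. We embed a canonical chain into it, and read off the conclusion on a club. This shows that an amalgam is unique \emph{after moving one of its sides}, which already gives Theorem \ref{intro-tame}. It also gives an amalgamation property for cubes of models, and this propagates from each dimension to the next (Section \ref{cube-sec}). In Section \ref{boundary-sec} we use two further dimensions to avoid moving any side.

Several ingredients have precedents. Reflection along a stationary set is familiar from the theory of almost free modules \cite{em}, and from Shelah's proof of smoothness in \cite[II.8]{shbook}. Trading one dimension for one cardinal is Shelah's method of excellence \cite{sh87b}, carried out for AECs in \cite{shva}. Indexing systems of models by a basis of a pregeometry goes back to Zilber \cite{zilber} (see also \cite{bhhkk}). Systems with a piece of a basis at each vertex, and a final induction like that of Lemma \ref{up-lem}, also appear in \cite{oai-ev}. The treatment of Vaughtian pairs follows \cite{sh394, gv1}. Only Corollary \ref{final-cor} depends on \cite{oai-ev}.

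\section{Background}

For the basic theory of AECs, see \cite{baldwin}. Until the proof of Theorem \ref{main-thm}, we assume:

\begin{hypothesis}\label{hyp}
$\K$ is an AEC with amalgamation and no maximal models. It is categorical in $\lambda > \kappa := \LS(\K)$. We put $\mu := \kappa^+$.
\end{hypothesis}

Joint embedding follows, so we work in a monster model $\C$. Types and saturation are in the sense of Galois types. A map, or a family of maps, is \emph{elementary} if a single automorphism of $\C$ extends it. We write $\ba \equiv_A \bb$ for $\tp(\ba/A) = \tp(\bb/A)$, and $\Ksat{\chi}$ for the class of $\chi$-saturated models in $\K_{\ge \chi}$. We use freely that $\chi$-saturated models are $\chi$-model-homogeneous.

\begin{fact}[\cite{shvi}, {\cite[\S\S4--5]{va-sat}}]\label{sat-fact}\
\begin{enumerate}
\item The model of size $\lambda$ is saturated.
\item If $\kappa \le \chi < \lambda$, then $\K$ is $\chi$-superstable and has $\chi$-symmetry. If moreover $\chi > \kappa$, then limit models of size $\chi$ are saturated.
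\item If $\kappa < \chi \le \lambda$, then $\Ksat{\chi}$ is an AEC with L\"owenheim--Skolem number $\chi$.
\end{enumerate}
\end{fact}

The following consequences of superstability are standard. See \cite{sh394} for (1), \cite[\S2]{vv} for (2), and \cite{sh394, gv1} for (3).

\begin{fact}\label{split-fact}\
\begin{enumerate}
\item Any type over a $\mu$-saturated model does not $\kappa$-split over some submodel of size $\kappa$.
\item Let $M_2 \in \K_\kappa$ be limit over $M_1$, and suppose that $q \in \gS(M_2)$ does not $\kappa$-split over $M_1$. Let $M \ge M_2$ have size less than $\lambda$. Then $q$ has an extension to $M$ that does not $\kappa$-split over $M_1$ and is algebraic only if $q$ is. If $\|M\| = \kappa$, the nonsplitting extension is unique.
\item There are a limit model $M_* \in \K_\kappa$ and $p \in \gS(M_*)$ such that $p$ has exactly one nonalgebraic extension to each $M \ge M_*$ of size $\kappa$. By (2), it has a nonalgebraic extension to each $M \ge M_*$ of size less than $\lambda$.
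\end{enumerate}
\end{fact}

\begin{fact}[Shelah's omitting type theorem; {\cite[II.1.10]{sh394}}, {\cite[\S9]{va-down}}]\label{omit-fact}
Let $M \le N$ be in $\K_{\ge \kappa}$, with $\|N\| \ge \beth_{(2^\kappa)^+}(\|M\|)$, and let $q \in \gS(M)$. Suppose that no element of $N$ realizes all the restrictions of $q$ to submodels of size $\kappa$. Then in every cardinal above $\kappa$ there is a model that is not $\mu$-saturated.
\end{fact}

We regard an Ehrenfeucht--Mostowski blueprint as a functor $\Phi$ from linear orders to $\K$. Each element of $\Phi(I)$ is a term in finitely many indices from $I$, and order embeddings induce elementary maps. Fix a blueprint $\Phi_0$ of size $\kappa$.

For a linear order $I$ and an ordinal $\beta$, let $I \cdot \beta$ be the sum of $\beta$ copies of $I$. Call an ordinal $\alpha$ \emph{suitable} if $\alpha \ge \kappa$, $\alpha > \omega$, and $\beta + \alpha = \alpha$ for all $\beta < \alpha$. For suitable $\alpha$, let $T_\alpha$ be the set of finite sequences from $\alpha$ with the Kleene--Brouwer order. The orders $T_\alpha$ form an increasing continuous chain, and $T_\alpha \cong T_\alpha \cdot \alpha + 1$.

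It follows that $T_\alpha \cdot \beta + T_\alpha \cong T_\alpha$ for $\beta < \alpha$. By induction on $\beta$, the order $T_\alpha \cdot \beta$ embeds in $T_\alpha$ for every $\beta < |\alpha|^+$. For a cardinal $\chi \ge \kappa$, put $Q_\chi := T_{\chi \cdot \omega} \cdot \omega$. This order has no last element, $Q_\chi + Q_\chi \cong Q_\chi$, and $Q_\chi \cdot \beta$ embeds in $Q_\chi$ for all $\beta < \chi^+$.

\begin{lemma}\label{em-lem}
Let $\alpha$ be suitable, with $\chi := |\alpha| < \lambda$. Let the blueprint $\Phi$ and the order $I$ have size at most $\chi$. Then every extension of $\Phi(I)$ of size $\chi$ embeds over $\Phi(I)$ into $\Phi(I + T_\alpha)$. In particular, $\Phi(I + T_\alpha \cdot \omega)$ is a limit model.
\end{lemma}
\begin{proof}
The extension embeds into the saturated model $\Phi(I + \lambda)$. The indices from $\lambda$ that are used have order type less than $\chi^+$.
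\end{proof}

\section{Weak tameness from categoricity}

For suitable $\alpha$, let
\[ M_\alpha := \Phi_0(T_\alpha \cdot \omega) \le A_\alpha := \Phi_0(T_\alpha \cdot (\omega + 1)). \]
We regard all of these as submodels of $A_\lambda$. The next lemma says that every model of size $\lambda$ contains a copy of $M_\chi$ that is in standard position with respect to a given copy of $A_\alpha$.

\begin{lemma}\label{big-lem}
Let $\alpha$ be suitable, and let $\chi$ be a cardinal with $\alpha < \chi < \lambda$. Let $f : A_\alpha \to \C$ be an embedding, and let $N \ge f[M_\alpha]$ have size $\lambda$. Then $f$ extends to an embedding $h : A_\chi \to \C$ with $h[M_\chi] \le N$.
\end{lemma}
\begin{proof}
By transfinite induction, it is enough to extend $f$ in this way to $A_{\alpha'}$, where $\alpha' := \alpha \cdot \omega$ is the next suitable ordinal. Put $\nu := |\alpha|$, and note that $\nu^+ < \lambda$.

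Let $C$ be the order $T_{\alpha'}$ with the points of $T_\alpha$ colored. Splitting according to the first entry gives $C \cong C \cdot \alpha + E$, for some colored order $E$. Hence $C \cdot \beta + C \cong C$ for $\beta < \alpha$. For $\epsilon < \nu^+$, let $C_\epsilon := E$ if $\cf(\epsilon) = \alpha$, and $C_\epsilon := C$ otherwise. Let $H_\delta := \sum_{\epsilon < \delta} C_\epsilon$.

We claim that for $\delta < \nu^+$ we have $H_{\delta + 1} \cong C$, and $H_\delta \cong C \cdot \cf(\delta)$ when $\delta$ is a limit. We use induction on $\delta$, and only the limit case needs an argument. Choose an increasing continuous cofinal sequence $\langle \delta_i : i < \cf(\delta) \rangle$, with $\delta_0 = 0$ and each $\delta_{i+1}$ a successor. No $\delta_i$ has cofinality $\alpha$. So the sum over $[\delta_i, \delta_{i+1})$ is isomorphic to $H_{\rho + 1}$ for some $\rho < \delta$, and hence to $C$. Thus $H_\delta \cong C \cdot \cf(\delta)$. Adding $C_\delta$ gives $C$, whether $\cf(\delta) < \alpha$ or $\cf(\delta) = \alpha$.

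Let $H^0_\delta$ be the colored part of $H_\delta$. When $\cf(\delta) = \omega$, the claim provides an isomorphism $i_\delta : \Phi_0(H_{\delta + 1}) \cong A_{\alpha'}$. It maps $\Phi_0(H_\delta)$, $\Phi_0(H^0_{\delta+1})$ and $\Phi_0(H^0_\delta)$ onto $M_{\alpha'}$, $A_\alpha$ and $M_\alpha$ respectively.

Build an increasing continuous chain $\langle N_\delta : 0 < \delta \le \nu^+ \rangle$ in $\K_\lambda$, together with increasing embeddings $F_\delta : \Phi_0(H^0_\delta) \to N_\delta$. At a stage $\delta$ of cofinality $\omega$, both $N$ and $N_\delta$ are saturated. So there is an automorphism $\pi_\delta$ of $\C$ such that $\pi_\delta[N] = N_\delta$ and $\pi_\delta f i_\delta$ extends $F_\delta$. Let $F_{\delta + 1} := \pi_\delta f i_\delta \rest \Phi_0(H^0_{\delta + 1})$. All other choices are arbitrary.

The model $N_{\nu^+}$ has size $\lambda$, so it is saturated. Therefore $F_{\nu^+}$ extends to an embedding $F : \Phi_0(H_{\nu^+}) \to N_{\nu^+}$. For club many $\delta$, we have $F[\Phi_0(H_\delta)] \le N_\delta$. Take such a $\delta$ of cofinality $\omega$. Then $\pi_\delta^{-1} F i_\delta^{-1}$ extends $f$ and maps $M_{\alpha'}$ into $N$.
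\end{proof}

\begin{theorem}\label{tame-thm}
Let $M$ be saturated, with $\kappa < \|M\| < \lambda$. If two types of finite tuples over $M$ agree on every submodel of size $\kappa$, then they are equal.
\end{theorem}
\begin{proof}
We use induction on $\chi := \|M\|$. By Lemma \ref{em-lem} and Fact \ref{sat-fact}, we may assume that $M = M_\chi$. The two types are realized by tuples of terms $\ba = t(\bi, \bj)$ and $\bb = t'(\bi, \bj)$, where $\bi$ lies in $T_\chi \cdot \omega$ and $\bj$ lies above it.

Choose a suitable $\alpha < \chi$ and $k < \omega$ such that $\bi$ lies in $T_\alpha \cdot k$. We may take $\bj$ in the last copy of $T_\alpha$ in $T_\alpha \cdot (\omega + 1)$, and choose there an increasing tuple $\bj'$ of the same length below $\bj$. Put $\bc := t(\bi, \bj')$. Then $\ba, \bb, \bc$ lie in $A_\alpha$, and $\ba \equiv_{M_\lambda} \bc$.

The model $M_\alpha$ either has size $\kappa$ or is saturated. So $\ba \equiv_{M_\alpha} \bb$, by the assumption or by the induction hypothesis. Some order embedding fixing $\bi$ and $\bj$ sends $T_\alpha \cdot \omega \cup \bj'$ into $T_\alpha \cdot \omega$. Therefore $\ba \equiv_{M_\alpha \bc} \bb$. Let $g$ be an automorphism fixing $M_\alpha \bc$ with $g(\ba) = \bb$, and put $N := g[M_\lambda]$. Then $\bb \equiv_N \bc$.

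Apply Lemma \ref{big-lem} to $N$ and the identity map of $A_\alpha$. We obtain an embedding $h$ that fixes $\bb$ and $\bc$ and sends $M_\chi$ into $N$. Hence $\bb \equiv_{M_\chi} \bc \equiv_{M_\chi} \ba$.
\end{proof}

\begin{corollary}\label{frame-cor}
For every $\chi \in (\kappa, \lambda)$, there is a type-full good $\chi$-frame on the saturated models of size $\chi$.
\end{corollary}
\begin{proof}
By \cite[\S5]{vv}, such a frame exists if $\K$ is superstable in every cardinal of $[\kappa, \chi]$, has $\chi$-symmetry, and is $(\kappa, \chi)$-weakly tame.
\end{proof}

\begin{corollary}\label{h1-cor}
Let $\delta$ be a nonzero multiple of $(2^\kappa)^+$ with $\beth_\delta \le \lambda$. Then $\K$ is categorical in $\beth_\delta$. In particular, if $\lambda \ge H_1$, then $\K$ is categorical in $H_1$.
\end{corollary}
\begin{proof}
Let $\|N\| = \beth_\delta$. We show by induction on $\nu \in [\kappa, \beth_\delta)$ that $N$ is $\nu^+$-saturated. Let $M \le N$ have size $\nu$, and let $q \in \gS(M)$. If $\nu > \kappa$, then $N$ is $\nu$-saturated, so after enlarging $M$ we may assume that $M$ is saturated.

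The model of size $\lambda$ is $\mu$-saturated. So by Fact \ref{omit-fact}, some element of $N$ realizes all the restrictions of $q$ of size $\kappa$. By Theorem \ref{tame-thm}, that element realizes $q$.
\end{proof}

\begin{corollary}\label{local-cor}
Let $\langle N_j : j < \delta \rangle$ be an increasing chain of $\mu$-saturated models whose union is saturated of size less than $\lambda$. Two types of finite tuples over the union that agree on every $N_j$ are equal.
\end{corollary}
\begin{proof}
By Theorem \ref{tame-thm}, it is enough to check that they agree on each submodel $N$ of size $\kappa$. We may assume that $\delta$ is regular and $\delta \le \kappa$. Enlarge $N$ to the union of a continuous chain of models $N'_j \le N_j$ of size $\kappa$, with $N'_{j+1}$ universal over $N'_j$.

By a back-and-forth argument, identify this union with $\Phi_0(Q_\kappa \cdot \delta)$, in such a way that each proper initial segment generates a submodel of some $N'_j$. The restrictions of the two types are realized in $\Phi_0(Q_\kappa \cdot \delta + Q_\kappa)$, by terms whose indices in $Q_\kappa \cdot \delta$ lie in some $Q_\kappa \cdot j$. They agree on $\Phi_0(Q_\kappa \cdot (j+1))$. Since $Q_\kappa \cdot \delta$ embeds in $Q_\kappa \cdot (j + 1)$ over $Q_\kappa \cdot j$, they are equal.
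\end{proof}

\section{The geometry of a minimal type}

\begin{hypothesis}\label{hyp2}
From now on $\lambda \ge \kappa^{+\omega}$, and $\K$ is categorical in a successor $\theta^+$ with $\mu \le \theta < \lambda$.
\end{hypothesis}

Fix $M_*$ and $p$ as in Fact \ref{split-fact}(3). Let $P$ be the set of realizations of $p$, and put $P(M) := P \cap M$. The models considered below contain $M_*$. By Theorem \ref{tame-thm}, if $M$ is saturated and $\kappa < \|M\| < \lambda$, then all elements of $P \setminus M$ have the same type over $M$.

\begin{lemma}\label{no-vp}
If $M \le N$ are $\mu$-saturated and $P(M) = P(N)$, then $M = N$.
\end{lemma}
\begin{proof}
Suppose not. By the L\"owenheim--Skolem property of $\Ksat{\mu}$, we may assume that both models have size $\mu$. Let $q \in \gS(M)$ be realized in $N \setminus M$. Choose $M_1 \le M_2 \le M$ of size $\kappa$ such that $M_* \le M_2$, $M_2$ is limit over $M_1$, and $q$ does not $\kappa$-split over $M_1$.

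For saturated $M' \ge M_2$ with $\mu \le \|M'\| < \lambda$, let $q_{M'}$ be the extension of $q \rest M_2$ to $M'$ that does not $\kappa$-split over $M_1$. It is nonalgebraic, and it is unique by Fact \ref{split-fact}(2) and Theorem \ref{tame-thm}.

All pairs $(a, c)$ such that $a$ realizes $q_{M'}$ and $c \in P \setminus M'$ have the same type over $M'$. Indeed, if $\|M'\| = \mu$, then $M' \cong_{M_2} M$. So $a$ lies in a saturated $N' \ge M'$ of size $\mu$ with $P(N') = P(M')$, and $\tp(c/N')$ is determined. The general case follows by Theorem \ref{tame-thm}.

Consequently, for any such pair there is a saturated $M'' \ge M'$ of the same size such that $c \in M''$ and $a$ realizes $q_{M''}$. This is because some such pair has this property.

Now build increasing continuous chains $M'_i \le N'_i$ ($i \le \theta \cdot \omega$) of saturated models of size $\theta$, and an element $a \in N'_0$ that realizes every $q_{M'_i}$. We can arrange that each element of each $P(N'_i)$ enters some $M'_j$. Corollary \ref{local-cor} takes care of limit stages. At the end we have a saturated model of size $\theta$ with a proper saturated extension that adds no element of $P$.

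Saturated models of size $\theta$ are isomorphic over $M_*$, so this can be iterated $\theta^+$ times. The resulting model of size $\theta^+$ contains at most $\theta$ elements of $P$. It is therefore not saturated, contradicting Fact \ref{sat-fact}(1) for $\theta^+$.
\end{proof}

\begin{lemma}\label{sat-lem}
If $M$ is $\mu$-saturated and $\|M\| > \mu$, then $|P(M)| = \|M\|$. If also $\|M\| \le \lambda$, then $M$ is saturated.
\end{lemma}
\begin{proof}
For the first part, apply Lemma \ref{no-vp} to a $\mu$-saturated submodel of size $|P(M)| + \mu$ that contains $P(M)$.

For the second, we show by induction on $\chi \in [\mu, \|M\|)$ that $M$ is $\chi^+$-saturated. It suffices to realize each $q \in \gS(M'_0)$, where $M'_0 \le M$ is saturated of size $\chi$.

Build continuous chains of saturated models $M'_i \le M$ and $N_i$ of size $\chi$, for $i \le \chi \cdot \omega$, with increasing embeddings $g_i : M'_i \to N_i$. Start with $g_0$ the identity and $q$ realized in $N_0$. Given $c \in P(N_i) \setminus g_i[M'_i]$, we can extend $g_i$ by sending an element of $P(M) \setminus M'_i$ to $c$. With suitable bookkeeping, the range of the last embedding contains every element of $P$ in the last $N_i$. By Lemma \ref{no-vp} that embedding is onto, so $q$ is realized in $M$.
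\end{proof}

Let $M_0 := \Phi_0(Q_\mu)$. It is saturated of size $\mu$, and we may assume that $M_* \le M_0$. The model $\Phi_0(Q_\mu + \lambda)$ contains more than $\mu$ elements of $P$. So some term $t(\bi, \bj)$, with $\bi$ in $Q_\mu$ fixed, takes values in $P$ and is not constant in $\bj$.

Define $\Phi(I) := \Phi_0(Q_\mu + I')$, where $I'$ results from $I$ by replacing each point $x$ with a tuple $\bj_x$. Identify $x$ with $t(\bi, \bj_x)$. Then $\Phi$ is a blueprint of size $\mu$, $M_0 \le \Phi(I)$, and $I \subseteq P$. Moreover $x \notin \Phi(I \setminus \{x\})$. Otherwise a new point next to $x$ would give the same value of $t$, and $t$ would be constant.

Let $M$ be saturated, with $\mu \le \|M\| < \kappa^{+\omega}$. A tuple $(c_1, \ldots, c_k)$ from $P$ is \emph{generic over $M$} if there are saturated models $M = N_0 \le \cdots \le N_k$ of size $\|M\|$ with $c_i \in N_i \setminus N_{i-1}$. We record three properties.

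\begin{enumerate}
\item[(G1)] Generic $k$-tuples have a unique type over $M$, and they are generic over saturated submodels of $M$. Uniqueness follows by induction on $k$, comparing two choices of $c_k$ with an element of $P$ outside a model that contains both choices of $N_{k-1}$.
\item[(G2)] If $M \le \Phi(I)$, then any tuple of distinct indices outside $I$ is generic over $M$. To see this, assume that $|I| = \|M\|$, add a copy of $Q_{\|M\|}$ at the end, and adjoin the indices one at a time.
\item[(G3)] Permutations of generic tuples are generic. This follows from (G1) and (G2).
\end{enumerate}

For $A \subseteq P$, let $\cl(A)$ consist of those $c \in P$ such that, for some finite $A_0 \subseteq A$, $c$ belongs to every saturated model of size $\mu$ containing $M_0 \cup A_0$. As in the proof of (G1), a tuple is generic over $M_0$ exactly when no entry is in the closure of the earlier ones. By (G3), $\cl$ is a pregeometry. The set $P(M)$ is closed for every $\mu$-saturated $M \ge M_0$, and $|\cl(A)| \le |A| + \mu$. The words \emph{independent} and \emph{basis} refer to $\cl$.

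\begin{lemma}\label{dom-lem}
Let $M$ be saturated of size $\chi \in [\mu, \kappa^{+\omega})$, and let $m \in P \setminus M$. There is a saturated $N \ge M$ of size $\chi$ containing $m$ such that $\bc$ is generic over $N$ whenever $m\bc$ is generic over $M$.
\end{lemma}
\begin{proof}
If this fails for one pair $(M, m)$ of size $\chi$, then it fails for all of them. Using (G3), we then build continuous chains $M'_\alpha \le N_\alpha$ ($\alpha < \chi^+$) of saturated models of size $\chi$, and tuples $\bc_\alpha$ in $M'_{\alpha + 1}$. We require that $m \in N_0 \setminus M'_\alpha$, and that $\bc_\alpha$ is generic over $M'_\alpha$ but not over $N_\alpha$.

Write $Q := Q_\chi$. By (G1), (G2) and Lemma \ref{em-lem}, there are increasing embeddings $M'_\alpha \to \Phi(Q \cdot \gamma_\alpha)$ over $M_*$, with $\gamma_\alpha$ increasing and continuous, that send $\bc_\alpha$ to indices in copy number $\gamma_\alpha$ of $Q$. Extend their union to an embedding $F : \bigcup_\alpha N_\alpha \to \Phi(Q \cdot \chi^+ + \lambda)$.

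For club many $\alpha$, we have $\gamma_\alpha = \alpha$ and $F[N_\alpha] \le \Phi(Q \cdot \alpha + \lambda)$. For such an $\alpha$, (G2) shows that $\bc_\alpha$ is generic over $N_\alpha$, a contradiction.
\end{proof}

\begin{lemma}\label{indep-lem}
Let $M \ge M_0$ be saturated, with $\mu < \|M\| < \kappa^{+\omega}$. Any two sequences of the same length $\gamma \le \|M\|$ that are independent over $P(M)$ have the same type over $M$.
\end{lemma}
\begin{proof}
Call a saturated $M \ge M_0$ \emph{tight} if every finite tuple independent over $P(M)$ is generic over $M$. The model $M_0$ is tight. If $M$ is tight and $N$ is as in Lemma \ref{dom-lem}, then $P(N) = \cl(P(M) \cup \{m\})$ and $N$ is tight. By Corollary \ref{local-cor}, a union of fewer than $\chi^+$ tight models of size $\chi$ forming a chain is tight.

Let $M$ be tight, and let $\langle a_i \rangle$, $\langle b_i \rangle$ be independent over $P(M)$, of length at most $\|M\|^+$. We obtain a continuous chain of tight models $N_i \ge M$ with $P(N_i) = \cl(P(M) \cup \{a_j : j < i\})$. Inductively, we embed $N_i$ over $M$ by sending each $a_j$ to $b_j$. The induction continues because $b_i$ lies outside the image of $N_i$. So the two sequences have the same type over $M$.

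It remains to show that $M$ is tight when $\|M\| > \mu$. Let $D$ be saturated of size $\mu$, with $M_0 \le D \le M$. We claim that there is $S \subseteq P$ of size $\mu$ such that every tuple independent over $S$ is generic over $D$.

If not, we find $\mu^+$ tuples, none of them generic over $D$, whose concatenation is independent. By the previous paragraph applied to $M_0$, we may assume that this concatenation is the sequence of indices of $\Phi(\mu^+)$. We may also assume that $D \le \Phi(\gamma + \lambda) \le \Phi(\mu^+ + \lambda)$ for some $\gamma < \mu^+$. This contradicts (G2).

By saturation, $S$ can be taken inside $M$. So a tuple independent over $P(M)$ is generic over every such $D$. By (G1) and Theorem \ref{tame-thm}, it is generic over $M$.
\end{proof}

\section{Amalgamation of cubes}\label{cube-sec}

In the rest of the paper, models are $\mu$-saturated and contain $M_0$, and maps fix $M_0$. A statement about cardinals $\chi$ holds \emph{eventually} if it holds for all sufficiently large $\chi < \kappa^{+\omega}$.

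\begin{definition}
An \emph{$n$-cube} is a family of models $C(s)$, indexed by the subsets $s$ of a set of $n$ \emph{directions}, with $C(s) \le C(t)$ for $s \subseteq t$. Its largest model is its \emph{top}. The other vertices form its \emph{boundary} $\partial C$. We put $P_{<s}(C) := \bigcup_{t \subsetneq s} P(C(t))$.

A \emph{basis} of $C$ is a family of pairwise disjoint \emph{blocks} $B_s$, with independent union, such that $P(C(s)) = \cl(\bigcup_{t \subseteq s} B_t)$ for all $s$. The cube is \emph{based} if it has a basis. It is \emph{large of size $\chi$} if it is based, $\chi > \mu$, and all its vertices and blocks have size $\chi$.
\end{definition}

A cube is based exactly when each $P(C(s))$ is independent from $\bigcup_{t \not\supseteq s} P(C(t))$ over $P_{<s}(C)$. In that case, any choice of bases of $P(C(s))$ over $P_{<s}(C)$ is a basis of $C$. If $w_0, \ldots, w_k$ are disjoint sets of directions of a large cube $C$, with $w_1, \ldots, w_k$ nonempty, then the $k$-cube $s \mapsto C(w_0 \cup \bigcup_{i \in s} w_i)$ is large. We say that it is obtained by \emph{merging}.

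For based $n$-cubes, write $X \le Y$ if the pair $(X, Y)$ is a based $(n+1)$-cube. Given that $X(s) \le Y(s)$ for all $s$, this is equivalent to each of the following:
\begin{itemize}
\item each $P(X(s))$ is independent from $P_{<s}(Y)$ over $P_{<s}(X)$;
\item some (equivalently, every) basis of $X$ extends blockwise to a basis of $Y$.
\end{itemize}
The added elements form a \emph{basis of $Y$ over $X$}. We call $Y$ a \emph{large extension} of $X$ if $(X,Y)$ is large.

The relation $\le$ is transitive. By finite character, the union of a $\le$-chain is based and extends each member. If $X_i \le Y_i$ along two chains, then $\bigcup_i X_i \le \bigcup_i Y_i$. An \emph{embedding} of cubes is an embedding of the tops that respects the vertices and whose image is $\le$ the target. Maps between bases are always required to respect the blocks.

We use two remarks repeatedly. First, by Lemma \ref{no-vp}, if $X \le Y$ and the basis of $Y$ over $X$ is empty, then $X = Y$. Second, suppose that $Y$ is large with basis $B$. Let $\mathcal{N}$ be an elementary submodel of a sufficiently large $H(\vartheta)$ containing the relevant objects, with $\mu < |\mathcal{N}| \subseteq \mathcal{N}$. Then $Y \cap \mathcal{N}$ is large with basis $B \cap \mathcal{N}$, and $Y \cap \mathcal{N} \le Y$. Thus $Y$ can be filtered by large cubes spanned by subsets of $B$.

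\begin{theorem}\label{cube-thm}
For each $n$, the following hold eventually for large $n$-cubes of size $\chi$.
\begin{enumerate}
\item[$(A_n)$] Suppose that $X \le Y$ and $X \le Z$, and that $g$ is an injection of a basis of $Y$ over $X$ into a basis of $Z$ over $X$. Then there are $W \ge Z$ and an embedding of $Y$ into $W$ over $X$ that extends $g$.
\item[$(E_n)$] Every cube has a large extension.
\item[$(I_n)$] Any two cubes are isomorphic.
\end{enumerate}
\end{theorem}

For $n = 0$, this follows from Lemmas \ref{sat-lem} and \ref{indep-lem}. In the next three lemmas, we fix $n$ and assume that the three statements hold for all sizes in $[\chi, \kappa^{+\omega})$. Unless another size is mentioned, $n$-cubes are large of size $\chi$. By $(E_n)$, the map $g$ in $(A_n)$ may be partial, and every cube has extensions of sizes $\chi^+$ and $\chi^{++}$.

\begin{lemma}\label{emb-lem}
Let $X \le Y$ and $X \le Z$. Let $g$ be an injection of a basis of $Y$ over $X$ into a basis of $Z$ over $X$. Then $g$ extends to an embedding of $Y$ into $Z$ over $X$ in each of the following cases.
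\begin{enumerate}
\item $Z$ is the union of a chain $X = Z_0 \le Z_1 \le \cdots$ of large extensions, and $g$ maps into a basis of $Z_1$ over $X$.
\item $Y$ and $Z$ are large of sizes $\chi_1$ and $\chi_2$, where $\chi \le \chi_1 \le \chi_2 < \kappa^{+\omega}$ and $\chi < \chi_2$.
\end{enumerate}
In the second case, if $g$ is onto, then the embedding is an isomorphism.
\end{lemma}
\begin{proof}
For (1), put $W_0 := Y$. By $(A_n)$, we find $W_{k+1} \ge Z_{k+1}$ and an embedding of $W_k$ into $W_{k+1}$ over $Z_k$ that sends a basis of $W_k$ over $Z_k$ into a basis of $Z_{k+1}$ over $Z_k$. At the first step we use $g$. The direct limit of the $W_k$ extends $Z$ and has empty basis over $Z$, so it equals $Z$.

For (2) with $\chi_1 = \chi$, apply (1) to a chain inside $Z$ spanned by subsets of the given basis. In general, use induction on $\chi_1$. Filter $Y$ by cubes whose size is the predecessor of $\chi_1$, and embed them one after the other. If $g$ is onto, then $Z$ has empty basis over the image.
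\end{proof}

Call $A$ a \emph{limit extension} of $X$ if it is the union of a chain $X = A_0 \le A_1 \le \cdots$ in which each $A_{k+1}$ is the union of an $\omega$-chain of large extensions starting at $A_k$. By Lemma \ref{emb-lem}(1), $A_{k+1}$ is universal over $A_k$. So any two limit extensions of $X$ are isomorphic over $X$.

\begin{lemma}\label{dim-lem}
Given cardinals $d_s \le \chi$, there are $X \le Y$ such that the blocks of a basis of $Y$ over $X$ have sizes $d_s$.
\end{lemma}
\begin{proof}
Start with a large extension $Y_0$ of some $X_0$. Choose a subset $S$ of a basis of $Y_0$ over $X_0$ whose blocks have sizes $d_s$.

Suppose that $X_k \le Y_k$, and that $S$ is part of a basis of $Y_k$ over $X_k$. Take large extensions $X_k \le X_{k+1} \le Z$. By $(A_n)$, embed $Y_k$ over $X_k$ into some $Y_{k+1} \ge Z$, sending $S$ into a basis of $Z$ over $X_{k+1}$, and the rest of the basis into a basis of $X_{k+1}$ over $X_k$. Rename so that this embedding is an inclusion. Then $S$ is a basis of $\bigcup_k Y_k$ over $\bigcup_k X_k$.
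\end{proof}

The next lemma is the version of Lemma \ref{big-lem} for cubes.

\begin{lemma}\label{copy-lem}
Let $A$ be a limit extension of $X$. For $\ell = 1, 2$, suppose that $(X, A) \le (U_\ell, W_\ell)$, where $U_\ell$ and $W_\ell$ are large of size $\chi^{++}$. Let $S_\ell$ be a subset of a basis of $U_\ell$ over $X$ whose blocks have size $\chi$, and let $h : S_1 \to S_2$ be a bijection.

Then there are $(N, B) \ge (X, A)$, extensions $W_\ell^+ \ge W_\ell$ of size $\chi^{++}$, and embeddings $f_\ell : B \to W_\ell^+$ over $A$, such that:
\begin{enumerate}
\item $B$ is a limit extension of $N$, and a basis of $A$ over $X$ is a basis of $B$ over $N$.
\item $S_\ell$ is a basis of $f_\ell[N]$ over $X$, and $f_2 f_1^{-1}$ extends $h$.
\item $(f_\ell[N], f_\ell[B]) \le (U_\ell, W_\ell^+)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{dim-lem} in $\chi^+$, there are $X^* \le N^*$ of size $\chi^+$, and a basis $S$ of $N^*$ over $X^*$ whose blocks have size $\chi$. Filter this pair by pairs $(X_\alpha, N_\alpha)$ of size $\chi$, for $\alpha < \chi^+$, such that $S$ is a basis of $N_\alpha$ over $X_\alpha$. By thinning out, we may assume that $X_{\alpha+1}$ and $N_{\alpha + 1}$ are limit extensions of $X_\alpha$ and $N_\alpha$. Fix isomorphisms $h_\alpha : (X, A) \cong (X_\alpha, X_{\alpha + 1})$. Fix also bijections $b_\ell : S \to S_\ell$ with $b_2 = h b_1$.

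Fix $\ell$. We build a continuous chain $\langle W^\alpha : \alpha \le \chi^+ \rangle$ of large cubes of size $\chi^{++}$, and increasing embeddings $e_\alpha : X_\alpha \to W^\alpha$. We also choose a map $b$ on $S$, and require that it is an injection into a basis of $W^\alpha$ over $e_\alpha[X_\alpha]$ for every $\alpha$.

At stage $\alpha$, Lemma \ref{emb-lem}(2) gives an automorphism $\pi_\alpha$ of $\C$ that maps $U_\ell$ onto $W^\alpha$, extends $e_\alpha h_\alpha \rest X$, and satisfies $\pi_\alpha b_\ell = b$. Put $W^{\alpha + 1} := \pi_\alpha[W_\ell]$ and $e_{\alpha + 1} := \pi_\alpha h_\alpha^{-1}$. The requirement on $b$ is preserved because $(X, A) \le (U_\ell, W_\ell)$. At limits it is preserved by finite character.

By Lemma \ref{emb-lem}(2) in $\chi^+$, the map $b \cup \bigcup_\alpha e_\alpha$ extends to an embedding $F : N^* \to W^{\chi^+}$. For club many $\delta$, $F$ maps each vertex of $N_\delta$ into the corresponding vertex of $W^\delta$. Choose one $\delta$ that works for both values of $\ell$.

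Identify $(X, A)$ with $(X_\delta, X_{\delta + 1})$ through $h_\delta$. Put
\[ (N, B) := (N_\delta, N_{\delta + 1}), \qquad f_\ell := \pi_\delta^{-1} F, \qquad W^+_\ell := \pi_\delta^{-1}[W^{\chi^+}]. \]
Clauses (1) and (2) are clear. Clause (3) holds because a basis of $A$ over $X$ is part of a basis of $W_\ell$ over $U_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube-thm}]
We pass from $n$ to $n + 1$. Let $(N, B)$ be a large $(n+1)$-cube of size $\chi$. Take extensions $U \ge N$ and $W \ge B$ of size $\chi^{++}$. By Lemma \ref{emb-lem}(2), embed $U$ in $W$ over $N$, sending its basis into a basis of $W$ over $B$ and leaving $\chi^{++}$ elements of each block unused. This gives a large $(U, W) \ge (N, B)$ of size $\chi^{++}$. Passing to a subcube proves $(E_{n+1})$.

For $(A_{n+1})$, let $(X, A) \le (N_\ell, B_\ell)$ for $\ell = 1, 2$. The given injection has two parts. The part $g_0$ acts on a basis of $N_1$ over $X$, and the part $g_1$ acts on the remaining blocks.

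We may assume that $A$ is a limit extension of $X$. Indeed, a limit extension of $A$ can be embedded by $(A_n)$ into an extension of $B_\ell$, with its basis over $A$ going to new basis elements. Extend $(N_\ell, B_\ell)$ to $(U_\ell, W_\ell)$ as above. Fix a basis of $U_\ell$ over $X$ that extends the given basis of $N_\ell$ over $X$.

Apply Lemma \ref{copy-lem} $\omega$ times. This produces a chain of pairs $(X_k, A_k)$, starting with $(X, A)$, and increasing embeddings $f_\ell$ of $A_k$ into extensions of $W_\ell$. We choose the sets $S_\ell$ as follows. Before step $k$, take $N^k_\ell \le U_\ell$ of size $\chi$, spanned over $X$ by a subset of the fixed basis, and containing $N_\ell$, $f_\ell[X_k]$ and the earlier $N^j_\ell$. Let $S_\ell$ be a subset of the fixed basis that includes a basis of $N^k_\ell$ over $f_\ell[X_k]$. At the first step, let $h$ extend $g_0$.

Let $(X_\omega, A_\omega)$ be the union. The cube $\bigcup_k N_\ell^k$ has empty basis over $f_\ell[X_\omega]$, so the two are equal. In particular, $N_\ell \le f_\ell[X_\omega]$.

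A basis of $A$ over $X$ is a basis of $A_\omega$ over $X_\omega$. So the remaining blocks of $B_\ell$ are part of a basis, over $f_\ell[A_\omega]$, of some cube $B'_\ell$ of size $\chi$ that extends both $B_\ell$ and $f_\ell[A_\omega]$. By $(A_n)$, the map $f_2 f_1^{-1} \cup g_1$ extends to an embedding of $B'_1$ into some $B_3 \ge B'_2$. Then $(f_2[X_\omega], B_3)$ is the required amalgam.

Finally, we prove $(I_{n+1})$ for sizes above $\chi$. Take two large $(n+1)$-cubes of such a size, with subcubes $(X, A)$ and $(X', A')$ of size $\chi$. By $(I_n)$ and $(A_n)$, these subcubes embed in a common cube of size $\chi$. Lemma \ref{emb-lem}(2) is now available in dimension $n + 1$. It shows first that the common cube embeds in each of the two given cubes, and then that the two are isomorphic over it.
\end{proof}

An \emph{isomorphism of boundaries} is a family of isomorphisms between corresponding vertices of the boundaries that is compatible with the inclusions. We use the same term for any other downward closed set of vertices.

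\begin{corollary}\label{top-cor}
For each $n \ge 1$, the following hold eventually for large $n$-cubes of size $\chi$.
\begin{enumerate}
\item A large extension of $X$ is universal over $X$.
\item An elementary isomorphism $\partial C \cong \partial C'$ extends to an isomorphism $C \cong C'$.
\item An elementary map on $\partial C$ extends to the top of $C$. The image of the top block can be prescribed to be any set of size $\chi$ that is independent over the elements of $P$ in the image of $\partial C$.
\end{enumerate}
\end{corollary}
\begin{proof}
By $(I_{n+1})$, every large extension is a limit extension. This gives (1).

By Lemma \ref{dim-lem}, there is a based $n$-cube whose top block is empty and whose other blocks have size $\chi$. Replacing its top by a limit model over it gives a large cube. So by $(I_n)$, the top of every large $C$ is a limit model over some $D$ that contains $\partial C$ and is spanned by the blocks of $\partial C$. Now (2) follows by a back-and-forth argument. For (3), extend the map to $D$ and apply Lemma \ref{indep-lem}.
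\end{proof}

\section{Uniqueness over the boundary}\label{boundary-sec}

\begin{theorem}\label{uniq-thm}
For each $n$, the following holds eventually.
\begin{enumerate}
\item[$(U_n)$] Every isomorphism between the boundaries of two large $n$-cubes of size $\chi$ extends to an isomorphism of the cubes.
\end{enumerate}
\end{theorem}

The statements $(U_0)$ and $(U_1)$ follow from $(I_0)$ and Corollary \ref{top-cor}(2). Fix $n \ge 1$, and assume that $(U_m)$ holds eventually for all $m \le n$. Take $\chi$ so large that these statements, and the results of Section \ref{cube-sec} in dimensions up to $n + 4$, hold from $\chi$ on. In this section, cubes have size $\chi$ unless otherwise stated.

\begin{lemma}\label{refl-lem}
Let $k \le n + 1$, and let $\Lambda$ be a downward closed set of vertices of a $k$-cube. Suppose that, in sizes $\chi$ and $\chi^+$, every isomorphism between the $\Lambda$-parts of two large $k$-cubes extends to the cubes.

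Let $(X, Y)$ and $(X', Y')$ be large. Let $\varphi$ be an isomorphism between the $\Lambda$-parts of $Y$ and $Y'$ that maps the $\Lambda$-part of $X$ onto that of $X'$. Then there are $Z \ge Y'$ and an elementary map $j \supseteq \varphi$ such that $j[X] = X'$ and $j[Y(s)] \le Z(s)$ for all $s$.
\end{lemma}
\begin{proof}
Build continuous chains $X_\alpha$ and $X'_\alpha$ ($\alpha < \chi^+$) of large cubes, with increasing isomorphisms $\varphi_\alpha$ between their $\Lambda$-parts. At stage $\alpha$, choose $h_\alpha : X \cong X_\alpha$ by $(I_k)$. By the assumption in $\chi$, there is $h'_\alpha : X' \cong X'_\alpha$ with $h'_\alpha \varphi = \varphi_\alpha h_\alpha$ on the $\Lambda$-part of $X$. Extend $h_\alpha$ and $h'_\alpha$ to automorphisms of $\C$, and put
\[ X_{\alpha + 1} := h_\alpha[Y], \qquad X'_{\alpha + 1} := h'_\alpha[Y'], \qquad \varphi_{\alpha + 1} := h'_\alpha \varphi h_\alpha^{-1}. \]

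The two unions are large of size $\chi^+$, so $\bigcup_\alpha \varphi_\alpha$ extends to an isomorphism $F$ between them. Choose $\delta$ with $F[X_\delta] = X'_\delta$. Choose $\beta > \delta$ such that $F$ maps each vertex of $X_{\delta + 1}$ into the corresponding vertex of $X'_\beta$. Take $j := (h'_\delta)^{-1} F h_\delta$ and $Z := (h'_\delta)^{-1}[X'_\beta]$.
\end{proof}

A \emph{face} of a cube consists of the vertices that omit a given direction.

\begin{corollary}\label{horn-cor}
Let $1 \le m \le n$. An isomorphism between two large $(m+1)$-cubes that is given on all faces but one extends to the cubes. The same holds in size $\chi^+$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{refl-lem} with $\Lambda$ the boundary of an $m$-cube. This gives an elementary isomorphism of the whole boundaries, and Corollary \ref{top-cor}(2) applies.
\end{proof}

We also need concrete large cubes. Let $\Psi(I) := \Phi(I^{<\omega})$, where $I^{<\omega}$ is ordered lexicographically. This is again a blueprint.

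\begin{lemma}\label{std-lem}
Let $I_0 < I_1 < \cdots < I_k$ be copies of $Q_\chi$, for any $k < \omega$. Then $V(s) := \Psi(I_0 \cup \bigcup_{i \in s} I_i)$, for $s \subseteq \{1, \ldots, k\}$, is a large cube.
\end{lemma}
\begin{proof}
The vertices are saturated by Lemma \ref{em-lem}. We show that $V$ is based by induction on $k$, allowing $I_0$ to be any finite sum of copies of $Q_\chi$. Write $V = (X, Y)$, where the extension from $X$ to $Y$ adds $I_1$. Both $X$ and $Y$ are based by the induction hypothesis.

Let $\bb$ be a finite tuple from $P(X(s))$, and let $\bc$ be one from $P_{<s}(Y)$. Move the finitely many indices of $\bc$ that lie in $I_1$ into $I_0$, above the other indices from $I_0$ that are involved. This gives $\bc'$ in $P_{<s}(X)$ with $\bb\bc \equiv_{M_0} \bb\bc'$. So $\bb$ has the same dimension over $P_{<s}(Y)$ as over $P_{<s}(X)$. That is, $X \le Y$.

Finally, $\chi$ many finite sequences from $I_0 \cup \bigcup_{i \in s} I_i$ meet every $I_i$ with $i \in s$. As indices of $\Phi$, they are independent over $P_{<s}(V)$. So all blocks have size $\chi$.
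\end{proof}

By $(I_k)$, any large cube with $k \le n + 4$ directions is isomorphic to such a $V$, with its directions listed in any order we like. The next two lemmas say that a map on a boundary is elementary as soon as it is elementary on certain parts of that boundary.

\begin{lemma}\label{one-lem}
Let $1 \le m \le n$, and let $V$ be large with directions $x_1, \ldots, x_m, y_1, y_2$. Let $V'$ result from merging $y_1$ and $y_2$, and let $V''$ be the face omitting $y_2$. Suppose that $\varphi$ is an isomorphism of $\partial V'$ onto the boundary of a large cube. If $\varphi$ is elementary on $\partial V''$, then it is elementary.
\end{lemma}
\begin{proof}
Write $\partial V' = T \cup R$, where $T := V(\{x_1, \ldots, x_m\})$ and $R$ is the union of the other faces. By Corollary \ref{horn-cor}, we may compose $\varphi$ with an isomorphism of cubes so that it is the identity on $R$ and maps $T$ onto $T$.

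Present $V$ as in Lemma \ref{std-lem}, with the orders $Y_1, Y_2$ that correspond to $y_1, y_2$ adjacent. An isomorphism $Y_1 + Y_2 \cong Y_1$ induces an elementary map $\sigma$ that fixes $T$ pointwise and sends $\partial V'$ onto $\partial V''$. Then $\varphi = \sigma^{-1} \varphi \sigma$, which is elementary.
\end{proof}

\begin{lemma}\label{two-lem}
Let $V$ be large with directions $x_1, \ldots, x_n, y_1, y_2, z_1, z_2$. Let $V'$ result from merging $y_1, y_2$ into $y$ and $z_1, z_2$ into $z$. Write $\partial V' = T_y \cup T_z \cup R$, where $T_y$ is the face omitting $z$, $T_z$ is the face omitting $y$, and $R$ is the union of the faces omitting some $x_i$. Let $R_1$ be the union of the faces of $V$ that omit $z_2$ and some $x_i$.

Suppose that $\varphi$ is an isomorphism of $\partial V'$ onto the boundary of a large cube, and that:
\begin{enumerate}
\item $\varphi$ is elementary on the union of the vertices of $V$ that lie below a vertex of $\partial V'$ and omit $y_2$.
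\item $\varphi$ is elementary on $T_y \cup T_z \cup R_1$.
\end{enumerate}
Then $\varphi$ is elementary.
\end{lemma}
\begin{proof}
Present $V$ as in Lemma \ref{std-lem}, using orders
\[ I_0 < X_1 < \cdots < X_n < Y_1 < Y_2 < Z_1 < Z_2. \]
Insert one more copy $Y_3$ of $Q_\chi$ just after $Y_2$, and put
\[ F := \Psi(I_0 + X_1 + \cdots + X_n + Y_1 + Y_2 + Y_3). \]

Regard $V'$ as an extension, in direction $y$, of $(n+1)$-cubes. Apply Lemma \ref{refl-lem} to $\varphi^{-1}$ on $R$; its hypothesis holds by Corollary \ref{horn-cor}. By Corollary \ref{top-cor}(1), we may take the cube $Z$ of that lemma to be the one obtained by adding $Y_3$. So after composing $\varphi$ with an elementary map, we may assume that:
\begin{itemize}
\item $\varphi$ is the identity on $R$;
\item $\varphi$ maps $T_z$ onto $T_z$;
\item $\varphi$ maps $T_y$ into $F$.
\end{itemize}

Let $\sigma$ be induced by an isomorphism $Y_1 + Y_2 \cong Y_1$. Let $\tau$ be induced by an automorphism of $Y_1 + Y_2 + Y_3$ that inverts this isomorphism on $Y_1$. Both fix $T_z$ pointwise, and $\tau[F] = F$. By (1), the map $\varphi' := \tau \varphi \sigma$ is elementary on $\partial V'$. It agrees with $\varphi$ on $T_z \cup R$, and it maps $T_y$ into $F$.

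Let $\bb$ enumerate $T_y$. By (2), $\varphi(\bb)$ and $\varphi'(\bb)$ have the same type over $T_z \cup R_1$. An isomorphism $Z_1 + Z_2 \cong Z_1$ induces an elementary map that fixes $F$ pointwise and sends $T_z \cup R$ into $T_z \cup R_1$. Hence $\varphi(\bb)$ and $\varphi'(\bb)$ have the same type over $T_z \cup R$. Since $\varphi'$ is elementary, so is $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq-thm}]
We prove $(U_{n+1})$. Let $d := \{x_1, \ldots, x_n, y\}$. As in Lemma \ref{std-lem}, form models $V(u)$ for the finite subsets $u$ of the set of directions $d \cup \omega$. Choose a basis $B_u$ of $P(V(u))$ over the smaller vertices. The union of the $B_u$ is independent.

For finite $w \subseteq \omega$, define an $(n+1)$-cube by $C_w(s) := V(s \cup w)$, for $s \subseteq d$. Let $C := \bigcup_w C_w$. This cube is large. By $(I_{n+1})$ and Corollary \ref{top-cor}(2), it is enough to show that any isomorphism $f$ from $\partial C$ onto the boundary of a large cube is elementary. Note that $f$ is elementary on each single face of $C$.

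Let $J := \bigcup \{ B_u : d \not\subseteq u \}$. The blocks of $\partial C$ are sent by $f$ to blocks of a basis of the other cube, so $f$ maps $J$ injectively onto an independent set. Call an embedding $g$ of the top of $C_v$ \emph{free} if it extends $f \rest \partial C_v$ and the image under $g$ of $\bigcup \{ B_u : d \subseteq u \subseteq d \cup v \}$ is independent over $f[J]$.

Suppose that $g$ is free, and that $V'$ is obtained from $V$ by merging. Suppose that each vertex of $\partial V'$ lies in a face of $C$ or in the top of $C_v$. Then $f \cup g$ sends the blocks of $\partial V'$ to disjoint sets with independent union. After adding a sufficiently big top, we see that $f \cup g$ is an isomorphism of $\partial V'$ onto the boundary of a large cube. So Lemmas \ref{one-lem} and \ref{two-lem} can be applied to $f \cup g$, and similarly to $f$ alone.

Put $w_k := \{i : i < k\}$ and $v_k := w_{k+1} \cup \{k + 2\}$. We build free embeddings $g_k$ of the tops of $C_{v_k}$, such that $g_{k+1}$ agrees with $g_k$ on the top of $C_{w_k}$.

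For $k = 0$, apply Lemma \ref{one-lem} over the base $V(v_0)$. The directions are $x_1, \ldots, x_n$, together with $y_1 := 1$ and $y_2 := y$. The smaller boundary lies in the face of $C$ omitting $y$, so $f$ is elementary on it. We conclude that $f$ is elementary on $\partial C_{v_0}$. Corollary \ref{top-cor}(3) gives $g_0$.

Suppose that $g_k$ has been constructed. Work over the base $V(w_k)$, with directions $x_1, \ldots, x_n$ and
\[ y_1 := k + 2, \qquad y_2 := y, \qquad z_1 := k, \qquad z_2 := \{k + 1, k + 3\}. \]
In the notation of Lemma \ref{two-lem}, let $\varphi$ be $g_k$ on $T_y$, and $f$ on $T_z \cup R$. Condition (1) of that lemma holds because the set in question lies in the face of $C$ omitting $y$, where $\varphi$ agrees with $f$.

For condition (2), note that $T_y \cup R_1$ lies in the top of $C_{v_k}$, where $\varphi$ agrees with $g_k$. So it suffices to show that $g_k \cup (f \rest T_z)$ is elementary. Apply Lemma \ref{one-lem} with $m = 1$, over the base $V(w_{k+1} \cup \{x_1, \ldots, x_n\})$, with directions $z_2, y_1, y_2$. The boundary of the merged square consists of $T_z$ and the top of $C_{v_k}$. The smaller boundary again lies in the face of $C$ omitting $y$. This proves condition (2).

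Thus $\varphi$ is elementary. Since $v_{k+1} = w_k \cup \{k, k+1, k+3\}$, the domain of $\varphi$ includes $\partial C_{v_{k+1}}$ and the top of $C_{w_k}$. These two together form the boundary of the large $(n+2)$-cube $(C_{w_k}, C_{v_{k+1}})$.

By Corollary \ref{top-cor}(3), the restriction of $\varphi$ to this boundary extends to an embedding $g_{k+1}$ of the top of $C_{v_{k+1}}$. We can send the new top block to a set that is independent over $f[J]$ together with the elements of $P$ in the range of $g_k$. Then $g_{k+1}$ is free.

The union of the restrictions of $g_k$ to the tops of $C_{w_k}$ is an embedding of the top of $C$ that extends $f$. So $f$ is elementary.
\end{proof}

\section{Categoricity transfer}\label{transfer-sec}

Choose increasing cardinals $\chi_n \in (\mu, \kappa^{+\omega})$ such that $(U_n)$ holds in every cardinal of $[\chi_n, \kappa^{+\omega})$.

\begin{lemma}\label{up-lem}
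For every $n$, $(U_n)$ holds in every cardinal $\chi \ge \chi_n$.
\end{lemma}
\begin{proof}
We use induction on $\chi \ge \kappa^{+\omega}$, for all $n$ at once. Let $f : \partial C \cong \partial C'$, where $C$ and $C'$ are large of size $\chi$. Take a continuous chain $\langle \mathcal{N}_\alpha : \alpha < \chi \rangle$ of elementary submodels containing $C$, $C'$, their bases and $f$. We require that $\mathcal{N}_\alpha \in \mathcal{N}_{\alpha + 1}$, that $|\mathcal{N}_\alpha| = |\alpha| + \chi_{n+1}$, and that $\alpha \cup |\mathcal{N}_\alpha| \subseteq \mathcal{N}_\alpha$.

Put $C_\alpha := C \cap \mathcal{N}_\alpha$ and $C'_\alpha := C' \cap \mathcal{N}_\alpha$. Then $(C_\alpha, C_{\alpha + 1})$ and $(C'_\alpha, C'_{\alpha + 1})$ are large $(n+1)$-cubes whose size is in $[\chi_{n+1}, \chi)$.

We build increasing isomorphisms $g_\alpha : C_\alpha \cong C'_\alpha$ that agree with $f$. Obtain $g_0$ from $(U_n)$, and take unions at limits. At a successor step, $g_\alpha$ and $f$ give an isomorphism between the boundaries of the two $(n+1)$-cubes, so $(U_{n+1})$ applies. The union of the $g_\alpha$ extends $f$.
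\end{proof}

\begin{theorem}\label{sat-categ}
Assume Hypotheses \ref{hyp} and \ref{hyp2}. Then $\Ksat{\mu}$ is categorical in every cardinal $\chi \ge \mu$. Moreover, types over $\mu$-saturated models are determined by their restrictions to submodels of size $\kappa$.
\end{theorem}
\begin{proof}
For $\chi \le \lambda$, use Lemma \ref{sat-lem} for the first statement. Every $\mu$-saturated model contains a copy of $M_0$, and if its size exceeds $\mu$, it is a large $0$-cube by Lemma \ref{sat-lem}. So categoricity in larger cardinals is $(U_0)$.

For the second statement, by Theorem \ref{tame-thm} we need only consider $M$ with $\|M\| \ge \lambda$. Suppose that $a$ and $b$ have the same type over every submodel of $M$ of size $\kappa$. Choose $M \le N' \le N$, with $a, b \in N'$, such that $(N', N)$ is large of size $\|M\|$.

Run the proof of Lemma \ref{up-lem} with $C = C' = (M, N)$ and $f$ the identity on $M$. Take $\mathcal{N}_0$ to contain $a$, $b$ and $N'$, and to have large enough size below $\kappa^{+\omega}$. By Theorem \ref{tame-thm}, $a \equiv_{M \cap \mathcal{N}_0} b$. Moreover, $N \cap \mathcal{N}_0$ is a limit model over $N' \cap \mathcal{N}_0$. So we can choose $g_0$ to send $a$ to $b$. The resulting automorphism of $N$ fixes $M$ and sends $a$ to $b$.
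\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Amalgamation divides $\K$ into at most $2^\kappa$ classes with joint embedding. By categoricity, exactly one of them has arbitrarily large models. That class is an AEC with amalgamation and no maximal models. The sizes of the models in each of the other classes are less than $\lambda$ and bounded below $H_1$. Since $\cf(H_1) > 2^\kappa$, there is a common bound below $H_1$. So we may assume Hypothesis \ref{hyp}.

Applying Theorem \ref{sat-categ} with the larger of the two categoricity cardinals in the role of $\lambda$, we obtain its conclusions. It remains to see which models are $\mu$-saturated.

Every model of size at least $\lambda$ is $\mu$-saturated, because the model of size $\lambda$ is. Up to isomorphism, there are at most $2^\kappa$ types over models of size $\kappa$. By Morley's omitting types theorem for AECs (see \cite{baldwin}), each of them is omitted only in models whose sizes are bounded below $H_1$. Hence there is $\chi \in [\mu, H_1)$ such that every model of size at least $\chi$ is $\mu$-saturated. By Theorem \ref{sat-categ}, $\K$ is $\chi$-tame and categorical in every $\lambda' \ge \min(\lambda, \chi)$.
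\end{proof}

We end by observing that the phenomenon found in \cite{oai-ch} cannot occur in the presence of amalgamation. We use the theorem of \cite{oai-ev} that an AEC categorical in unboundedly many cardinals is categorical in all sufficiently large ones.

\begin{corollary}\label{final-cor}
An AEC with amalgamation that is categorical in unboundedly many cardinals is categorical in every cardinal $\lambda' \ge H_1$.
\end{corollary}
\begin{proof}
By the theorem just quoted, it is categorical in a successor above $H_1$. Apply Theorem \ref{main-thm}.
\end{proof}

\begin{thebibliography}{BHH$^+$14}

\bibitem[Bal09]{baldwin} J.~T. Baldwin, \emph{Categoricity}, University Lecture Series 50, American Mathematical Society, 2009.

\bibitem[BK09]{bk} J.~T. Baldwin and A.~Kolesnikov, \emph{Categoricity, amalgamation, and tameness}, Israel J. Math. 170 (2009).

\bibitem[BHH$^+$14]{bhhkk} M.~Bays, B.~Hart, T.~Hyttinen, M.~Kes\"al\"a and J.~Kirby, \emph{Quasiminimal structures and excellence}, Bull. London Math. Soc. 46 (2014).

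\bibitem[EM02]{em} P.~C. Eklof and A.~H. Mekler, \emph{Almost free modules}, revised edition, North-Holland, 2002.

\bibitem[GV06a]{gv1} R.~Grossberg and M.~VanDieren, \emph{Shelah's categoricity conjecture from a successor for tame abstract elementary classes}, J. Symbolic Logic 71 (2006).

\bibitem[GV06b]{gv2} R.~Grossberg and M.~VanDieren, \emph{Categoricity from one successor cardinal in tame abstract elementary classes}, J. Math. Log. 6 (2006).

\bibitem[HS90]{hs} B.~Hart and S.~Shelah, \emph{Categoricity over $P$ for first order $T$ or categoricity for $\phi \in L_{\omega_1, \omega}$ can stop at $\aleph_k$ while holding for $\aleph_0, \ldots, \aleph_{k-1}$}, Israel J. Math. 70 (1990).

\bibitem[Ope26a]{oai-ch} OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, September 2026, github.com/openai/math.

\bibitem[Ope26b]{oai-ev} OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 2026, github.com/openai/math.

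\bibitem[She83]{sh87b} S.~Shelah, \emph{Classification theory for non-elementary classes I, Part B}, Israel J. Math. 46 (1983).

\bibitem[She99]{sh394} S.~Shelah, \emph{Categoricity for abstract classes with amalgamation}, Ann. Pure Appl. Logic 98 (1999).

\bibitem[She09]{shbook} S.~Shelah, \emph{Classification theory for abstract elementary classes}, College Publications, 2009.

\bibitem[SV24]{shva} S.~Shelah and S.~Vasey, \emph{Categoricity and multidimensional diagrams}, J. Eur. Math. Soc. 26 (2024).

\bibitem[SV99]{shvi} S.~Shelah and A.~Villaveces, \emph{Toward categoricity for classes with no maximal models}, Ann. Pure Appl. Logic 97 (1999).

\bibitem[VV15]{vv} M.~VanDieren and S.~Vasey, \emph{On the structure of categorical abstract elementary classes with amalgamation}, arXiv preprint, September 2015.

\bibitem[Vas17a]{va-down} S.~Vasey, \emph{Downward categoricity from a successor inside a good frame}, Ann. Pure Appl. Logic 168 (2017).

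\bibitem[Vas17b]{va-sat} S.~Vasey, \emph{Saturation and solvability in abstract elementary classes with amalgamation}, Arch. Math. Logic 56 (2017).

\bibitem[Vas19]{va-spec} S.~Vasey, \emph{The categoricity spectrum of large abstract elementary classes}, Selecta Math. 25 (2019).

\bibitem[Vas20]{va-two} S.~Vasey, \emph{Tameness from two successive good frames}, Israel J. Math. 235 (2020).

\bibitem[Zil05]{zilber} B.~Zilber, \emph{A categoricity theorem for quasi-minimal excellent classes}, in Logic and its Applications, Contemp. Math. 380, American Mathematical Society, 2005.

\end{thebibliography}

\end{document}
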